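# Finite-time blow-up for the hydrostatic Euler equations under the local Rayleigh condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-dimensional hydrostatic Euler equations are locally well posed in Sobolev spaces when the velocity profiles are strictly convex. We prove that singularities form inside this class. We construct a smooth periodic solution whose gradient blows up in finite time, while its velocity and vorticity stay bounded and its profiles stay uniformly convex. We also prove that every strictly convex solution other than a shear flow leaves the class in finite time, both forward and backward.

## 1. Introduction

We consider the hydrostatic Euler equations on $\mathbb T\times[0,1]$, where $\mathbb T=\mathbb R/\mathbb Z$:

$$u_t+uu_x+vu_y+P_x=0,\qquad u_x+v_y=0,\qquad P_y=0,\qquad v|_{y=0,1}=0. \tag{1.1}$$

The vorticity $\omega=u_y$ is transported by the flow. The flux $\int_0^1u\,dy$ is a constant, which a Galilean transformation can set to zero. The *local Rayleigh condition* is

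$$u_{yy}>0\quad\text{on }\mathbb T\times[0,1]. \tag{R}$$

### Previous results

In general (1.1) is ill posed in Sobolev spaces [Re, HN]. Under (R), it was solved locally in time by Brenier [B1] and Masmoudi–Wong [MW], and derived from the Euler equations in [Gr, B2, MW]. We use the following result.

**Theorem [MW].** *Let $s\ge4$ be an integer and let $\omega_0\in H^s$ satisfy $\partial_y\omega_0\ge c>0$. Then (1.1) has a unique solution satisfying (R) with $\omega\in C([0,T];H^s)\cap C^1([0,T];H^{s-1})$. The time $T>0$ depends only on $s$, $c$ and $\|\omega_0\|_{H^s}$.*

Blow-up for (1.1) was proved by Cao–Ibrahim–Nakanishi–Titi [CINT] and Wong [Wo]. It was described in detail by Collot–Ibrahim–Lin [CIL] and Collot–Ibrahim–Qian [CIQ]. In all these works $u$ is constant on a vertical line, so (R) fails from the start.

Under (R), the best result I know is due to Cañulef-Aguilar [Ca]. Suppose that $\partial_x\omega_0\not\equiv0$ and that initially $\iint\omega\omega_x/\omega_y\ge0$ or $\iint u^2\omega\omega_x/\omega_y\ge0$. He proved that $\|\omega\|_{H^4}$ or $\|1/\omega_y\|_\infty$ then becomes unbounded in finite time. As he points out, this does not say which of the two happens. In particular, it leaves open whether convex data can produce a singularity at all.

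### New results

**Theorem 1.** *There are $T,c>0$ and a solution of (1.1), of class $C^\infty$ on $\mathbb T\times[0,1]\times[0,T]$ outside the segment $\{x=0,\ t=T\}$, with the following properties.*

1. *The functions $u$ and $\omega$ are bounded, and $u_{yy}\ge c$ throughout.*
2. *The difference of wall velocities $h(x,t)=u(x,1,t)-u(x,0,t)$ satisfies*
$$\|h_x(\cdot,t)\|_\infty\asymp\frac1{T-t},\qquad |h(x,T)|\asymp|x|^{1/3}\quad\text{for small }x\neq0.$$

*In particular, $\|u_x(t)\|_\infty$ and $\|\omega_x(t)\|_\infty$ are bounded below by a positive multiple of $(T-t)^{-1}$.*

The second result removes the sign assumptions of [Ca].

**Theorem 2.** *Let $\omega_0\in H^4$ satisfy (R) and $\partial_x\omega_0\not\equiv0$. Then the maximal $H^4$ solution satisfying (R) has finite lifespan in both time directions. The lifespan obeys the explicit bound (6.3).*

So shear flows are the only solutions that remain in the Masmoudi–Wong class for all positive times. Theorem 1 shows that the class can be left through a singularity alone. An elementary example in §2.3 shows that it can also be left through loss of convexity alone. We make no claim that the singularity of Theorem 1 is stable.

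### The idea

Let $U$ be a convex profile with $U(0)=U(1)=0$. A small vertical displacement $u=U(y+\gamma(x,t))$ preserves the flux to first order. This mode is familiar from formal theories of channel flow [PS]. Both wall velocities solve Burgers' equation with the same force $-P_x$. Subtracting the two equations suggests

$$\gamma_t+(U'(0)+U'(1))\gamma\gamma_x\approx0,$$

so an asymmetric profile should steepen. The difficulty is to realize this in an exact solution that stays convex.

We use the integrable structure of the equations. As for Benney's equations [Za, Gi, Te], the distribution of $u$ solves a Vlasov equation, and so does its Cauchy transform. We obtain two first integrals of this Vlasov equation from a nonlinear Riemann–Hilbert problem whose jump is a canonical transformation. This device comes from the twistor construction for the dispersionless KP hierarchy [TT, MS]. Our task is to find a jump that yields smooth convex profiles, and to solve the problem uniformly up to the singular time.

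## 2. Reduction to a kinetic statement

Put $F(w)=(1+w)^{-1/2}$, so that $\int_{-1}^0F=2$. Sections 3–5 prove the following.

**Proposition 3.** *For every sufficiently small $\theta>0$ there are $0<x_0<1/2$ and $t_0>0$ with the following property. On $\mathcal R=([-x_0,x_0]\times[-t_0,0])\setminus\{(0,0)\}$ there are smooth real functions $\Phi,p_*,p_0,p_1$, the last three bounded, with $p_*<\min(p_0,p_1)$. There is also a smooth real function $\ell(x,t,p)$, defined near $\{p_*\le p\le\max(p_0,p_1)\}$. They satisfy:*

**(a)** *$\ell_t+p\ell_x+\Phi\ell_p=0$ and $\partial_tp_1+p_1\partial_xp_1=\Phi$.*

**(b)** *$\inf\ell_p>0$, $\ \ell(p_*)=-1$, $\ \ell(p_0)=0$ and $|\ell(p_1)|\le1/10$.*

**(c)** *For $j=0,1$,*
$$\int_{p_*}^{p_0}p^jF(\ell)\,dp+\theta\int_{p_0}^{p_1}p^j(1-\ell)\,dp=\int_{-1}^0w^jF(w)\,dw.$$

**(d)** *The function $h=p_1-p_0$ extends continuously by $h(0,0)=0$, and $-h_x\asymp(h^2+|t|)^{-1}$. For each $t$, the function $h(\cdot,t)$ has a zero, which tends to $0$ as $t\to0$.*

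We first deduce Theorem 1.

### 2.1. A local solution

Choose a smooth function $F_1$ on $(-1,1/5]$ such that

$$F_1(w)=\theta(1-w)\ \text{ for }|w|\le\tfrac15,\qquad F_1=F/2\ \text{ near }-1,\qquad F'<F_1'<0.$$

This is possible because $\theta$ is small and $0<F(w)/2-6\theta/5<F(w)-F(-1/5)$ for $w$ near $-1$. Put $F_0=F-F_1$. Both $F_0$ and $F_1$ are positive and have negative derivatives.

Define $\mathcal L(\sigma)$ by $\mathcal L(0)=-1$ and

$$\sigma=2/F_1(\mathcal L(\sigma))\quad(\sigma>0),\qquad \sigma=-2/F_0(\mathcal L(\sigma))\quad(\sigma<0).$$

Near zero, $\mathcal L(\sigma)=-1+\sigma^2/16$. Hence $\mathcal L$ is smooth on a compact interval, and $\mathcal L'(\sigma)/\sigma$ is smooth and positive there.

Let $\sigma_0=-2/F_0(0)$ and $\sigma_1(x,t)=2/F_1(\ell(x,t,p_1))$. For $\sigma_0\le\sigma\le\sigma_1$, define $V(x,t,\sigma)$ by $\ell(x,t,V)=\mathcal L(\sigma)$. Then $V(\sigma_i)=p_i$. Set

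$$H=\frac{V_\sigma}{\sigma}=\frac{\mathcal L'(\sigma)}{\sigma\,\ell_p},\qquad \mathcal Y=\int_{\sigma_0}^{\sigma}H\,d\sigma'.$$

By (b), $H$ is smooth, positive and bounded above. By (a),

$$V_t+VV_x=\Phi,\qquad H_t+(VH)_x=0,\qquad (\partial_t+p_1\partial_x)\sigma_1=0. \tag{2.1}$$

Substituting $p=V$ on each side of $\sigma=0$ gives

$$\int_{\sigma_0}^{\sigma_1}V^jH\,d\sigma=\frac12\int_{p_*}^{p_0}p^jF_0(\ell)\,dp+\frac12\int_{p_*}^{p_1}p^jF_1(\ell)\,dp.$$

By (c), this equals $1$ for $j=0$ and $-2/3$ for $j=1$. So $\sigma\mapsto\mathcal Y$ is a diffeomorphism onto $[0,1]$. Define

$$u(x,\mathcal Y,t)=V,\qquad v(x,\mathcal Y,t)=\mathcal Y_t+V\mathcal Y_x. \tag{2.2}$$

The material derivative is $\partial_t+V\partial_x$ at fixed $\sigma$. Thus the momentum equation holds with $P_x=-\Phi$. The chain rule gives

$$u_x+v_y=\frac{H_t+(VH)_x}{H}=0.$$

Clearly $v=0$ at $y=0$. Applying $\partial_t+p_1\partial_x$ to $\mathcal Y(x,t,\sigma_1)=1$ shows that $v=0$ at $y=1$.

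We have a smooth solution of (1.1) over $\mathcal R$ with constant flux. The functions $u$ and $u_y=\sigma$ are bounded, and $u_{yy}=1/H$ has a positive lower bound. The wall velocities are $p_0$ and $p_1$. By (d), $\|h_x(\cdot,t)\|_\infty\asymp|t|^{-1}$ and $|h(x,0)|^3\asymp|x|$.

### 2.2. A periodic solution

We need two standard consequences of the energy method of [MW].

*Smooth convex data give smooth local solutions.* Consider the squared $H^s$ norm of $\omega$, with the weight $1/\omega_y$ on the term $|\partial_x^s\omega|^2$. In its time derivative, the only term that loses a derivative is

$$\iint\partial_x^sv\,\partial_x^s\omega=\iint\partial_x^{s+1}u\,\partial_x^su=0.$$

Each other commutator is a product of two factors, controlled by $i$ and $j$ derivatives of $\omega$, where $i,j\le s$ and $i+j\le s+2$. For $s\ge8$, the lower-order factor is bounded in $L^\infty$ by $\|\omega\|_{H^{s-1}}$. The $H^s$ estimate is therefore linear once $\|\omega\|_{H^{s-1}}$ and $1/\omega_y$ are bounded. By induction, smoothness persists on the interval of existence in $H^7$.

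*Propagation has finite speed.* Let $u,\tilde u$ be smooth solutions satisfying (R) over a compact rectangle in $(x,t)$, with the same flux. Denote differences by hats, and put

$$\mathcal E=\int_0^1\frac{\hat\omega^2}{\tilde\omega_y}\,dy,\qquad \mathcal F=\int_0^1\Big(\frac{u\hat\omega^2}{\tilde\omega_y}+\hat u^2\Big)dy.$$

We have

$$(\partial_t+u\partial_x+v\partial_y)\hat\omega+\hat u\tilde\omega_x+\hat v\tilde\omega_y=0.$$

Also $2\int\hat v\hat\omega\,dy=\partial_x\int\hat u^2dy$ and $\int\hat u^2dy\le\int\hat\omega^2dy$. Hence $|\mathcal E_t+\mathcal F_x|+|\mathcal F|\le C\mathcal E$. Gronwall's inequality on trapezoids gives local uniqueness, in either time direction.

Now let $u$ be the solution of §2.1. Take a smooth cutoff $0\le\chi\le1$, supported in $0<|x|<x_0$ and equal to $1$ on $x_0/4\le|x|\le3x_0/4$. The datum

$$\tilde u(x,y,0)=\chi(x)u(x,y,0)+(1-\chi(x))u(x_0,y,0)$$

is smooth on $\mathbb T\times[0,1]$, satisfies (R), and has flux $-2/3$.

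The symmetry $(x,t,v)\mapsto(-x,-t,-v)$ preserves (1.1) and (R). So this datum has a smooth backward solution $\tilde u$ satisfying (R). For small $T$, the solutions $u$ and $\tilde u$ agree near $|x|=x_0/2$ when $-T\le t\le0$, and the zero of $h$ stays in $|x|<x_0/2$.

Use $u$ on $|x|\le x_0/2$ and $\tilde u$ on the rest of $\mathbb T$. Since the flux is constant, we may take $P=-\int_0^1u^2dy$, which is periodic. Translating time by $T$ proves Theorem 1. ∎

### 2.3. Loss of convexity without a singularity

Fix $0<\varepsilon<1$. For $0\le\sigma\le1$ put

$$V=(\sigma-\tfrac12)^2,\qquad \mathcal Y=\sigma+\varepsilon\int_{1/4}^{V}\sin2\pi(x-tp)\,dp.$$

Then $H=\mathcal Y_\sigma\ge1-\varepsilon$ and $H_t+VH_x=0$. Moreover $\mathcal Y=0,1$ at $\sigma=0,1$. So (2.2) defines a global smooth solution with $P=0$. It satisfies

$$u_{yy}=2H^{-3}\big(1+\pi\varepsilon t(2\sigma-1)^3\cos2\pi(x-tV)\big).$$

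Thus (R) holds exactly when $|t|<1/(\pi\varepsilon)$.

## 3. A canonical transformation

**Conventions for §§3–5.** We set $\eta=10^{-3}$, and $K$ is a large absolute constant fixed in §4.1. We choose $\theta$ small, then $\delta$ small depending on $\theta$, then $r_0$ small depending on both. The constants in $C$, $c$, $O(\cdot)$ and $\asymp$ do not depend on $\theta,\delta,r_0$. Logarithms and powers are principal. A holomorphic map is called *real* if it commutes with complex conjugation.

Let $I=[-1,0]$ and

$$G_0(\lambda)=\int_I\frac{F(w)\,dw}{\lambda-w},\qquad \lambda\notin I.$$

Off the negative axis, this equals $(1+\lambda)^{-1/2}\big(2\log(1+\sqrt{1+\lambda})-\log\lambda\big)$. Hence

$$G_0(\lambda)=\log4-\log\lambda+O(|\lambda\log\lambda|)\quad(\lambda\to0), \tag{3.1}$$

and

$$-(1+\lambda)G_0'(\lambda)=\tfrac12G_0(\lambda)+\frac1\lambda.$$

The right side is the Cauchy transform of a positive measure on $I$, so it has no zeros off $I$. Therefore

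$$\lambda G_0'(\lambda)\ne0\quad(\lambda\notin I),\qquad \lambda G_0'(\lambda)\to-1\quad(\lambda\to0). \tag{3.2}$$

Put $\kappa=\theta/(1-2\theta)$. For $(\lambda,n)\in(\mathbb C\setminus I)\times\mathbb C$, define

$$a=\lambda e^{-\kappa n},\qquad b=\lambda e^{(1+\kappa)n},\qquad Q=ab=\lambda^2e^n. \tag{3.3}$$

A direct computation gives

$$\Omega:=(1-2\theta)\,da\wedge db=d\log\lambda\wedge dQ=Q\,d\log\lambda\wedge dn.$$

The functions $a$ and $b$ will become the two first integrals.

Call $(a,b)\in\mathbb C^2$ *admissible* if each of $a^2$ and $ab$ either has modulus less than $\delta/2$ or has argument in $(-1,1)$. For such a number $w$ we have $|w+\delta|\asymp|w|+\delta$ and $|\arg(w+\delta)|<1$. On the admissible set, define the real holomorphic function

$$\ell=a\Big(\frac{ab+\delta}{a^2+\delta}\Big)^{\theta}. \tag{3.4}$$

It approximates $\lambda$ but is holomorphic at $a=b=0$. Finally, put

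$$L=\log(\ell/a)-\kappa n,\qquad G=G_0(\ell)+(1-\ell)L. \tag{3.5}$$

Note that $\ell=\lambda e^L$.

For real $j\in[1,4]$, let $W_j$ be the set of $(\lambda,n)$ with $\operatorname{dist}(\lambda,I)>\eta|\lambda|/(4j)$ that satisfy at least one of the following:

- **(A)** $|\lambda|<2j$, $\ |\arg(-\lambda)|<j/20$, and $\big|n-2\log|\lambda|\big|<j/10$;
- **(B)** $|\lambda|<j\delta$ and $\big|n-2\log|\lambda|\big|<jK$.

The fibres of $W_j$ over $\lambda$ are discs centred at $2\log|\lambda|$. For fixed $j<j'$, the set $W_{j'}$ contains a neighbourhood of $W_j$ of fixed size in the coordinates $(\log\lambda,n)$. Cauchy estimates in these coordinates are therefore uniform.

**Lemma 4.** *There is a real holomorphic map $g=(g_1,g_2):W_2\to\mathbb C^2$, with $|g|\le\theta|\lambda|^{1/2}$, such that $\Lambda=\lambda e^{g_1}$ and $M=Qe^{g_2}$ satisfy*

$$G_0(\Lambda)=G,\qquad d\log\Lambda\wedge dM=\Omega. \tag{3.6}$$

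*Proof. Step 1: $G$ is close to $G_0(\lambda)$.* On $W_4$ we have $|a|\asymp|\lambda|^{1-2\kappa}$ and $|ab|\asymp|\lambda|^4$. The pair $(a,b)$ is admissible, by its arguments in case (A) and by its size in case (B). Also $\operatorname{Im}L=O(\theta)$.

The quotient $(|ab|+\delta)/(|a|^2+\delta)$ lies between $1$ and $|b/a|$, and $|a|\,|b/a|^\theta=|\lambda|$. Thus

$$c|\lambda|\le|\ell|\le C|\lambda|^{1-2\kappa}.$$

Since $\theta(1+2\kappa)=\kappa$, we have $L\to0$ as $\delta\to0$, uniformly where $|\lambda|$ is bounded below. This gives $\ell\notin I$ when $|\lambda|\ge1/2$. When $|\lambda|\le1/2$, the point $\lambda$ makes an angle at least $\eta/16$ with the negative axis. In that case $\ell\notin I$ because $\operatorname{Im}L=O(\theta)$, and $L=\log\ell-\log\lambda$. So $G$ is holomorphic on $W_4$.

For small $|\lambda|$, (3.1) gives, uniformly in $\delta$,

$$G-G_0(\lambda)=[G_0(\ell)+\log\ell]-[G_0(\lambda)+\log\lambda]-\ell L=O(|\lambda|^{3/4}).$$

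Together with the convergence $L\to0$, this yields

$$\varepsilon:=\sup_{W_4}|\lambda|^{-1/2}|G-G_0(\lambda)|\longrightarrow0\qquad(\delta\to0).$$

*Step 2: construction of $\Lambda$.* By (3.2), the maps $\tau\mapsto G_0(\lambda e^\tau)$ have derivatives bounded above and below on a fixed disc around $0$, uniformly on $W_4$. The inverse function theorem gives a real holomorphic $g_1=O(\varepsilon|\lambda|^{1/2})$ with $G_0(\lambda e^{g_1})=G$.

By Cauchy estimates and the contraction principle, the map $(\lambda,n)\mapsto(\Lambda,n)$ has an inverse on $W_3$. It has the form $\lambda=\Lambda e^{\tilde g(\Lambda,n)}$, with $|\tilde g|+|\Lambda\tilde g_\Lambda|\le C\varepsilon|\Lambda|^{1/2}$. In these coordinates,

$$\Omega=\big(\Lambda^2e^n+E(\Lambda,n)\big)\,d\log\Lambda\wedge dn,$$

where $E$ is real holomorphic and $|E|\le C\varepsilon|\Lambda|^{9/2}$.

*Step 3: construction of $M$.* Let $U$ be the projection of $W_3$ to the first coordinate. With $dA$ denoting area measure, set

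$$M=\Lambda^2e^n+\int_{2\log|\Lambda|}^{n}E(\Lambda,n')\,dn'+\frac{\Lambda^5}{\pi}\int_U\frac{E(\zeta,2\log|\zeta|)}{\zeta^5\,\bar\zeta\,(\Lambda-\zeta)}\,dA(\zeta).$$

The $\bar\Lambda$-derivative of the second term is $-E(\Lambda,2\log|\Lambda|)/\bar\Lambda$. That of the third term is its negative. Hence $M$ is holomorphic, and it is real by symmetry. Since $M_n=\Lambda^2e^n+E$, we get $d\log\Lambda\wedge dM=\Omega$.

Finally,

$$\int_{\mathbb C}|\zeta|^{-3/2}|\Lambda-\zeta|^{-1}dA(\zeta)=C|\Lambda|^{-1/2},$$

so $M=\Lambda^2e^n(1+O(\varepsilon|\Lambda|^{1/2}))$. Returning to $(\lambda,n)\in W_2$ and taking $\delta$ small completes the proof. ∎

## 4. The Riemann–Hilbert problem

### 4.1. Domains and an explicit model

The parameter $\xi=(r,h,k)$ ranges over the convex set

$$\mathcal C=\{0<r<r_0,\ |h|<1.1\,r,\ |k|<0.1\,r\}.$$

Its vertex $\xi=0$ will correspond to the singularity. For $z\in\mathbb C$ put

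$$Y=z^2+(h+k)z+r^2,\qquad \rho=r+|\operatorname{Re}z|,\qquad D=\frac{\operatorname{dist}(z,[-1,2r])}{\rho}.$$

We cover the plane by an inner and an outer region,

$$\mathcal A=\{D<3\eta\},\qquad \mathcal B=\{D>\eta\}.$$

We also use the smaller cover $\mathcal A'=\{D<5\eta/2\}$, $\mathcal B'=\{D>3\eta/2\}$. Each $z\in\mathcal A'$ is the centre of a disc of radius $c\rho$ contained in $\mathcal A$. The vertical segment from $z$ to the real axis lies in $\mathcal A'$.

For real $z$ we have $Y\ge\rho^2/5$. On $\mathcal A$ we have $|\operatorname{Im}z|<3\eta\rho$. Therefore

$$\operatorname{Re}Y\asymp|Y|\asymp\rho^2\quad\text{on }\mathcal A. \tag{4.1}$$

If $z\in\mathcal A$ and $|z|\ge r^{1/2}$, then

$$|z|<1.1,\qquad|\arg(-z)|<4\eta,\qquad |Y/z^2-1|+|h/z|\le Cr^{1/2}. \tag{4.2}$$

On $\mathcal B$,

$$\operatorname{dist}(z,[-1,2r])\ge\tfrac\eta2(r+|z|). \tag{4.3}$$

In particular, $\log(1-h/z)$ is holomorphic and uniformly bounded on $\mathcal B$.

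Define $\lambda^0,Q^0$ on $\mathcal B$, and $n^0$ on $\mathcal A\cap\mathcal B$, by

$$\lambda^0=z(1-h/z)^\theta,\qquad Q^0=z(z-h)Y,\qquad n^0=\log Y+(1-2\theta)\log(1-h/z).$$

Under (3.3), the pair $(\lambda^0,n^0)$ corresponds to $a=zY^{-\kappa}$, $b=(z-h)Y^{1+\kappa}$ and $Q=Q^0$.

By (4.1) and (4.3), the quantity $\big|n^0-2\log|\lambda^0|\big|$ has an absolute bound on $\mathcal A\cap\mathcal B$. We fix $K$ larger than this bound. Then

$$(\lambda^0,n^0)\in W_1\quad\text{and}\quad|\lambda^0|\asymp\rho\qquad\text{on }\mathcal A\cap\mathcal B. \tag{4.4}$$

Indeed, the distance condition follows from (4.3) and $\lambda^0=z(1+O(\theta))$. Condition (B) holds when $|z|\le r^{1/2}$, because $r_0$ is small. Otherwise (A) holds by (4.2).

Statements (4.1) and (4.4) remain true if we keep the domains fixed and move $\xi$ in a complex ball of radius $\eta r/10$. We take $K$ large enough to cover this case too.

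### 4.2. Solving the problem

**Lemma 5.** *For each $\xi\in\mathcal C$ there are real holomorphic maps $\varphi:\mathcal A\to\mathbb C^2$ and $\psi:\mathcal B\to\mathbb C^2$, with $\psi(\infty)=0$ and $\|\varphi\|_\infty+\|\psi\|_\infty\le C\theta$, such that*

$$\psi-\varphi=g\big(\lambda^0e^{\varphi_1},\ n^0+\varphi_2-2\varphi_1\big)\quad\text{on }\mathcal A\cap\mathcal B. \tag{4.5}$$

*On $\mathcal A'$ and $\mathcal B'$ they depend analytically on $\xi$. Near each $\xi$, this dependence extends holomorphically, with the same bounds, to a complex ball of radius $cr$.*

*Proof.* Let $\chi$ be a Lipschitz function of $D$, equal to $1$ for $D\le7\eta/4$ and to $0$ for $D\ge9\eta/4$. Then $|\nabla\chi|\le C/\rho$. For $f$ holomorphic on $\mathcal A\cap\mathcal B$, put

$$\mathcal Tf(z)=\frac1\pi\int\frac{f\,\bar\partial\chi}{z-\zeta}\,dA(\zeta),\qquad S_Af=(\chi-1)f-\mathcal Tf,\qquad S_Bf=\chi f-\mathcal Tf.$$

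The functions $S_Af$ and $S_Bf$ are holomorphic on $\mathcal A$ and $\mathcal B$ respectively. They satisfy $S_Bf-S_Af=f$ and $S_Bf(\infty)=0$. By Liouville's theorem, this splitting is unique.

The integral $\int_{|\zeta|<2}|\zeta|^{-1/2}|z-\zeta|^{-1}dA$ is bounded in $z$. Hence

$$\|S_Af\|_\infty+\|S_Bf\|_\infty\le C\|\rho^{-1/2}f\|_\infty, \tag{4.6}$$

with $C$ independent of $r$.

Thus (4.5) is equivalent to

$$\varphi=S_A\big[g(\lambda^0e^{\varphi_1},n^0+\varphi_2-2\varphi_1)\big].$$

Restrict $\varphi$ to a ball of small absolute radius in the supremum norm. By (4.4), the argument of $g$ lies in $W_{3/2}$. There $g$ and its derivatives in $(\log\lambda,n)$ are $O(\theta\rho^{1/2})$. By (4.6), the right side has size $O(\theta)$ and Lipschitz constant $O(\theta)$. It therefore has a unique fixed point in the ball, which is real by symmetry.

Keep the domains fixed and let the parameter range over the complex ball of §4.1. The same iteration converges uniformly, so its limit is holomorphic in the parameter. The uniqueness argument also applies to the cover $\mathcal A',\mathcal B'$. For nearby real parameters, it identifies this limit on the smaller cover with the solution defined using their own domains. ∎

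Write $\varphi_3=\varphi_2-2\varphi_1$. From now on, $a,b,\Lambda,M$ denote the following functions of $(z,\xi)$:

$$a=zY^{-\kappa}e^{\varphi_1-\kappa\varphi_3},\qquad b=(z-h)Y^{1+\kappa}e^{\varphi_1+(1+\kappa)\varphi_3}\qquad\text{on }\mathcal A, \tag{4.7}$$

$$\Lambda=\lambda^0e^{\psi_1},\qquad M=Q^0e^{\psi_2}\qquad\text{on }\mathcal B. \tag{4.8}$$

On the overlap, they are the functions of §3 evaluated at $(\lambda,n)=(\lambda^0e^{\varphi_1},n^0+\varphi_3)$. In particular, (3.6) holds there.

## 5. Proof of Proposition 3

### 5.1. A polynomial identity

Expand at $z=\infty$:

$$p:=z+p_0,\qquad \Lambda=p+\frac{\Pi}{p}+O(p^{-2}),\qquad M=\Lambda^4+\sum_{j\le3}c_j\Lambda^j. \tag{5.1}$$

This defines real-analytic, real-valued functions $p_0,\Pi,c_j$ on $\mathcal C$. The function $p_0=-\theta h+\lim_{z\to\infty}z\psi_1$ is bounded, by Cauchy's estimate on $|z|>2$.

Let $d_\xi$ denote the differential in $\xi$ at fixed $z$. Contracting the second identity in (3.6) with $\partial_z$ gives

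$$N:=(1-2\theta)(a_z\,d_\xi b-b_z\,d_\xi a)=\frac{\Lambda_z\,d_\xi M-M_z\,d_\xi\Lambda}{\Lambda}.$$

The first expression is holomorphic on $\mathcal A'$ and the second on $\mathcal B'$. So the coefficients of the one-form $N$ are entire in $z$. Near infinity, $N=\Lambda_z\sum_{j\le3}\Lambda^{j-1}dc_j$. Liouville's theorem gives

$$N=(p^2+\Pi)\,dc_3+p\,dc_2+dc_1. \tag{5.2}$$

We now estimate this polynomial on $-r\le z\le r$. Fix such a point $(z,\xi)$, and let $\mu$ be the value of $r^{2\kappa}$ there. On a complex ball of radius $cr$ around the point, (4.1) and (4.7) give

$$\mu a=z+O(\theta r),\qquad b/\mu=(z-h)Y+O(\theta r^3).$$

The constant $\mu$ cancels in $N$. By Cauchy estimates, $N=d_\xi[(z-h)Y]+O(\theta r^2)$. That is,

$$N=z^2dk+z\,d(r^2-h^2-hk)-d(hr^2)+O(\theta r^2). \tag{5.3}$$

By (5.2), the error is a quadratic polynomial in $z$. Its coefficient of $z^j$ is therefore $O(\theta r^{2-j})$.

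### 5.2. The coordinates $x,t$ and the proof of (d)

The coefficient of $z^2$ gives $dc_3=dk+O(\theta)$. Since $\mathcal C$ is convex, $c_3$ has a limit $c_3^*$ at the vertex, and $c_3-c_3^*=k+O(\theta r)$. The equation $c_3=c_3^*$ therefore defines an analytic surface

$$k=k(r,h),\qquad |k|\le C\theta r,\qquad|\nabla k|\le C\theta,$$

over the whole sector $\{0<r<r_0,\ |h|<1.1r\}$. We restrict to this surface from now on.

Comparing the remaining coefficients in (5.2) and (5.3) gives

$$dc_2=d(r^2-h^2)+O(\theta r),\qquad dc_1+p_0\,dc_2=-d(hr^2)+O(\theta r^2). \tag{5.4}$$

In particular, $c_1,c_2$ are Lipschitz and have limits $c_1^*,c_2^*$ at the vertex. Define

$$x=c_1-c_1^*,\qquad t=c_2^*-c_2.$$

Then

$$N=dx-p\,dt. \tag{5.5}$$

By (5.4), $-t=r^2-h^2+O(\theta r^2)$ and $-\partial_rt\asymp r$. Put $h_0=r_0/2$ and fix $|h|\le h_0$. As $r$ increases from $|h|/1.1$ to $r_0$, the quantity $-t$ increases to a value above $h_0^2$. Its initial limit is negative if $h\ne0$, and zero if $h=0$.

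Hence each $(h,t)\in[-h_0,h_0]\times[-h_0^2,0]$ other than $(0,0)$ determines a unique $r$. It depends analytically on $(h,t)$, and $r^2\asymp h^2+|t|$. At fixed $t$, (5.4) gives $\partial_hr=h/r+O(\theta)$ and

$$-\partial_hx=r^2+2h^2+O(\theta r^2)\asymp h^2+|t|. \tag{5.6}$$

The function $x(h,t)$ extends continuously by $x(0,0)=0$, and it is strictly decreasing in $h$. Choose $x_0\in(0,1/2)$, and then $t_0\in(0,h_0^2)$, so small that

$$x(h_0,t)<-x_0<x(0,t)<x_0<x(-h_0,t)\qquad(-t_0\le t\le0).$$

We can now solve for $h$, and hence for $\xi$, as a smooth function of $(x,t)\in\mathcal R$. Set $p_1=p_0+h$. Statement (d) follows from (5.6).

### 5.3. Proof of (a) and (b)

Use the coordinates $(x,t,p)$, with $z=p-p_0$ in the interval $\mathcal A'\cap\mathbb R$. The functions $a,b$ are real-valued there. By (5.5), for some smooth function $\Phi$,

$$(1-2\theta)\,da\wedge db=dp\wedge(dx-p\,dt)+\Phi\,dx\wedge dt.$$

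This form is closed, so $\Phi_p=0$. It is nowhere zero, and its contraction with

$$X=\partial_t+p\,\partial_x+\Phi(x,t)\,\partial_p$$

vanishes. Therefore $Xa=Xb=0$. Since $b$ has a simple zero at $p=p_1$, we get $\partial_tp_1+p_1\partial_xp_1=\Phi$.

Next, the pair $(a,b)$ is admissible throughout $\mathcal A$. If $|z|\le r^{1/2}$, then $|a^2|$, $|ab|$ and $\rho^4$ are less than $\delta/2$. Otherwise, (4.2) shows that $a^2$ and $ab$ have arguments in $(-1,1)$, and that $|ab|\asymp\rho^4$. In both cases, $|ab+\delta|\ge c\rho^4$.

So (3.4) defines a real holomorphic function $\ell$ on $\mathcal A$. It is a function of $a$ and $b$, so $X\ell=0$. This proves (a).

On $\mathcal A'$, Cauchy estimates give $|\varphi_z|\le C\theta/\rho$. Hence

$$a_z=Y^{-\kappa}(1+O(\theta)),\qquad|a|\le C\rho|Y|^{-\kappa},\qquad|(ab)_z|\le C\rho^3.$$

It follows that

$$\ell_z=\frac\ell a\left[a_z\Big(1-\frac{2\theta a^2}{a^2+\delta}\Big)+\frac{\theta a\,(ab)_z}{ab+\delta}\right]=\frac\ell a\,Y^{-\kappa}\,(1+O(\theta)).$$

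Both $\ell/a$ and $Y^{-\kappa}$ have argument $O(\theta)$. Moreover $|\ell/a|\ge c\delta^\theta$ and $|Y^{-\kappa}|\ge c$. Thus, uniformly in $\xi$,

$$\operatorname{Re}\ell_z\ge c\,\delta^\theta\quad\text{on }\mathcal A'. \tag{5.7}$$

This is the estimate that gives uniform convexity.

At $z=0$ we have $\ell=0$. At $z=h$ we have $|\ell|\le Cr^{1-2\kappa}\le1/10$. At the point $z=-1-2\eta\in\mathcal A'$ we have $\ell=z(1+O(\theta))<-1$. So there is a unique $z_*\in(-1-2\eta,\min(0,h))$ with $\ell(z_*)=-1$, and it depends smoothly on $(x,t)$. Setting $p_*=p_0+z_*$ proves (b).

### 5.4. Proof of (c)

Let $\Gamma=\{D=2\eta\}$, oriented counterclockwise. This curve lies in $\mathcal A'\cap\mathcal B'$ and encloses $[z_*,\max(0,h)]$. Since $\kappa(1-2\theta)=\theta$, equations (3.5) and (3.6) give, near $\Gamma$,

$$G_0(\Lambda)=G_0(\ell)-\theta(1-\ell)\log(1-h/z)+(1-\ell)\big(\log(\ell/a)-\kappa\log Y-\kappa\varphi_3\big).$$

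We multiply by $p^j/(2\pi i)$, where $j=0,1$, and integrate over $\Gamma$.

On the left, move the contour to infinity. This is allowed because $\Lambda=z(1+O(\theta))$ avoids $I$ on $\mathcal B$, by (4.3). Since $\Lambda=p+O(1/p)$,

$$G_0(\Lambda)=\frac1p\int_IF+\frac1{p^2}\int_IwF+O(p^{-3}).$$

The left side therefore contributes $\int_Iw^jF(w)\,dw$.

On the right, the last term is holomorphic on $\mathcal A$ and contributes zero. Since $-\log(1-h/z)=\int_0^h(z-w)^{-1}dw$, the middle term contributes

$$\theta\int_{p_0}^{p_1}p^j(1-\ell)\,dp.$$

For the first term, integrate (5.7) along vertical segments. This shows that $\operatorname{Im}\ell$ has the sign of $\operatorname{Im}z$ on $\mathcal A'$. So $G_0(\ell)$ is holomorphic on $\mathcal A'\setminus[z_*,0]$. Its boundary value from below minus its boundary value from above is $2\pi iF(\ell)$. Its singularities at the endpoints are of inverse square root and logarithmic type. Collapsing the contour onto the segment gives $\int_{p_*}^{p_0}p^jF(\ell)\,dp$.

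This proves (c). The proofs of Proposition 3 and Theorem 1 are complete. ∎

## 6. Proof of Theorem 2

Let $u$ be an $H^4$ solution satisfying (R) on $[0,T]$. Put $A=\|\omega_0\|_\infty$ and $m=\min_yu$. The range of $u(x,\cdot,t)$ is an interval $[m,\bar m]$ of length at most $A$. The notation of this section is independent of §§3–5.

**Step 1: three transported functions.** Along a fluid particle, $(x,p)=(x,u)$ follows the area-preserving $C^1$ flow

$$\dot x=p,\qquad\dot p=-P_x.$$

Let $\mathcal U_t$ be the open set of $(x,p)$ with $m<p<\bar m$ and $p\ne u(x,0,t),u(x,1,t)$. It is the image of $\{\omega\neq0\}$ under $(x,y)\mapsto(x,u)$, with the two wall curves removed. Hence the flow carries $\mathcal U_0$ onto $\mathcal U_t$.

For $(x,p)\in\mathcal U_t$, let $f^\pm=1/|\omega|$ at the point where $u=p$ and $\pm\omega>0$. Put $f^\pm=0$ if there is no such point. Both functions are transported by the flow. Where $f^\pm\ne0$,

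$$f_p^\pm=-\frac{\omega_y}{|\omega|^3}<0,\qquad f_x^\pm=-qf_p^\pm,\qquad q:=u_x-\frac{\omega\omega_x}{\omega_y}.$$

Let $f=f^++f^-$, extended by zero, and define

$$G(x,t,z)=\int_0^1\frac{dy}{z-u}=\int\frac{f\,dp}{z-p}.$$

For smooth $\phi$, equation (1.1) gives

$$\partial_t\int_0^1\phi(u)\,dy+\partial_x\int_0^1u\phi(u)\,dy=-P_x\int_0^1\phi'(u)\,dy.$$

Taking $\phi(u)=(z-u)^{-1}$ yields $G_t+zG_x-P_xG_z=0$.

By Sobolev embedding, the first derivatives of $f$ are locally Hölder continuous in $p$ on $\mathcal U_t$. By the Plemelj formulas, $G$ and its first derivatives extend continuously to $\mathcal U_t$ from above. Write $G(p+i0)=R-i\pi f$. Then the vector

$$\Psi=(R,f^+,f^-)$$

is transported by the flow.

**Step 2: a bound on rotation.** Along trajectories, $\frac d{dt}\Psi_p=-\Psi_x$ and $\frac d{dt}\Psi_x=P_{xx}\Psi_p$. So $W=\Psi_x\times\Psi_p$ is conserved.

If $W\ne0$, the vector $\Psi_p$ rotates monotonically in the plane $W^\perp$, with angular speed $|W|/|\Psi_p|^2$. It stays in a half-plane, because $f_p^++f_p^-<0$. Along every trajectory, therefore,

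$$\int_0^T\frac{|W|}{|\Psi_p|^2}\,dt\le\pi. \tag{6.1}$$

**Step 3: a bound on size.** The density $f$ is nonincreasing on $(m,\infty)$ and has integral $1$. So it is an average of the densities $\mathbf 1_{(m,s)}/(s-m)$ with respect to a probability measure $\nu(ds)$. It follows that

$$G_z=-\frac1{z-m}\int\frac{d\nu(s)}{z-s}. \tag{6.2}$$

By Kolmogorov's weak-type inequality, the boundary value of the last integral exceeds $\tau$ in modulus on a set of measure at most $C/\tau$. Also $|\Psi_p|\le|G_z|$. The Cauchy–Schwarz inequality now gives

$$\int_m^{\bar m}|\Psi_p|^{1/4}dp\le CA^{1/2}.$$

Write $|W|^{1/9}=(|W|/|\Psi_p|^2)^{1/9}(|\Psi_p|^{1/4})^{8/9}$ and integrate in $(x,p,t)$. Hölder's inequality and (6.1) give

$$T\iint_{\mathcal U_0}|W|^{1/9}\le(\pi A)^{1/9}(CTA^{1/2})^{8/9}.$$

Thus, with an absolute constant $C$,

$$T\le C\,\|\omega_0\|_\infty^5\Big(\iint_{\mathcal U_0}|W|^{1/9}\,dx\,dp\Big)^{-9}. \tag{6.3}$$

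The same bound holds backward in time.

**Step 4: $W$ vanishes identically only for shear flows.** Suppose that $W\equiv0$ at $t=0$, and fix $x$. By (6.2), the function $\zeta=G_x/G_z$ is holomorphic off $[m,\bar m]$. It tends to zero at infinity, because $\int_0^1u_x\,dy=0$.

On $\mathcal U_0$, the vector $\Psi_x$ is a real multiple of $\Psi_p$, and the multiplier is the boundary value of $\zeta$. By reflection, $\zeta$ is holomorphic except possibly at $m$ and the two wall velocities.

On bounded sets, $|G_x|\le C|\operatorname{Im}z|^{-2}$ and $|G_z|\ge c|\operatorname{Im}z|$. The mean value inequality for $|\zeta|^{1/4}$ then shows that these singularities are at most poles. To remove each one, it suffices to bound $\zeta$ along one ray.

- At $m$ and $\bar m$, approach along the real axis from outside $[m,\bar m]$. There $-\zeta$ is an average of $u_x$ with the positive weight $(z-u)^{-2}$.
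- At a wall velocity $p_w\in(m,\bar m)$, the density $f$ is locally bounded and has a jump. So $\nu$ has an atom at $p_w$. At $z=p_w+i\tau$, we get $|G_z|\ge c/\tau$ and $|G_x|\le C/\tau$.

By Liouville's theorem, $\zeta=0$. Hence $\Psi_x=0$, and $q\equiv0$ by continuity.

We finish as in [Ca]. The identity $q=0$ reads $u_x=\beta\omega$, where $\beta=\omega_x/\omega_y$. Differentiating in $y$ gives $\beta_y=0$. With $h=u|_{y=1}-u|_{y=0}$, we obtain

$$\beta h=\int_0^1u_x\,dy=0,\qquad h_x=\beta\int_0^1\omega_y\,dy.$$

On the open set $\{\beta\ne0\}$ we would have both $h=0$ and $h_x\ne0$. So this set is empty, and $u_x\equiv0$.

Consequently, the right side of (6.3) is finite whenever $\partial_x\omega_0\not\equiv0$. ∎
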